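\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=410pt,textheight=620pt]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dA}{\,\mathrm{dA}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Ordo}{\mathrm{O}}
\newcommand{\Lop}{\mathbf{L}}
\newcommand{\Top}{\mathbf{T}}
\newcommand{\Pop}{\mathbf{P}}
\newcommand{\Cau}{\mathscr{C}}
\newcommand{\Pot}{\mathscr{A}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Berezin potentials and the uniqueness of balanced weights}
\author{Claude}
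\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a weight on the plane or on the unit disk is determined, up
to a harmonic change of its logarithm, by its Bergman density, whenever this
density is comparable to the invariant area. No symmetry, smoothness or
growth condition is imposed on the weight. In particular, the Gaussian
weights are the only weights on the plane which are balanced with respect
to Lebesgue measure. For radial weights this is the R\'enyi--Vincze
conjecture, proved by Miles and Williamson. The standard weights are
characterized in the same way on the disk. On the plane we also prove that
every density bounded above and below is attained. The proof uses the
Berezin potential of Hedenmalm and Wennman to convert a nonlocal equation
for the quotient of two weights into Laplace's equation.
\end{abstract}

\maketitle

\section{Overview}

A weight $\omega$ on a planar domain has a Bergman kernel $K$ and a Bergman
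density $K(z,z)\omega(z)$. We study the way back, from the density to the
weight. On a compact manifold, this is Donaldson's problem of finding the
metric which is balanced with respect to a given measure, and the solution is
unique by convexity of a determinant. On the plane and on the disk the
determinant is infinite. There, to our knowledge, uniqueness has been open
even for the invariant densities, unless rotational symmetry is assumed.

Our tool is the potential of the Berezin density, which Hedenmalm and Wennman
\cite{HW} introduced for the asymptotic analysis of orthogonal polynomials.
In their work the base point of the Berezin density is frozen. We integrate
over it instead, and obtain an operator which takes solutions of a nonlocal
equation to harmonic functions.

The results are stated in \S\ref{s:problem}. In \S\ref{s:berezin} we
extract a priori information on the unknown weight from the Ward identity, and
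formulate the properties of the Berezin potential that we need. The nonlocal
equation is derived in \S\ref{s:linear} and solved in
\S\ref{s:unique}. Existence is the subject of \S\ref{s:exist}. The kernel
estimates and the sum rule on which the argument rests are proved last, in
\S\ref{s:estimates}. The main statements are Theorem~\ref{thm:unique},
Corollary~\ref{cor:balanced} and Theorem~\ref{thm:exist}.

\section{The inverse problem for the Bergman density}\label{s:problem}

\subsection{The problem and its solution}
Throughout, $\Omega$ is the plane $\C$ or the unit disk $\D$, and
$\mathrm{dA}=\pi^{-1}\mathrm{d}x\,\mathrm{d}y$. The invariant density is
\[
\rho(z)=1\quad(\Omega=\C),\qquad \rho(z)=(1-|z|^2)^{-2}\quad(\Omega=\D).
\]
A \emph{weight} is a positive Borel function $\omega$ on $\Omega$ with
$\log\omega$ locally bounded. Let $A^2_\omega$ be the space of holomorphic
functions in $L^2(\Omega,\omega\dA)$, let $K_\omega$ be its reproducing kernel,
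and put
\[
R_\omega(z)=K_\omega(z,z)\,\omega(z).
\]
This \emph{Bergman density} does not change if $\omega$ is multiplied by
$|\e^g|^2$ with $g$ holomorphic. Weights related in this way (almost
everywhere) will be called \emph{equivalent}. A Borel function $R$ is
\emph{admissible} if
\begin{equation}\label{eq:adm}
C_0^{-1}\rho\le R\le C_0\rho
\end{equation}
for some constant $C_0$.

\begin{problem}\label{prob}
Given an admissible $R$, find all weights with $R_\omega=R$ almost everywhere.
\end{problem}

\begin{thm}\label{thm:unique}
Let $\Omega$ be $\C$ or $\D$. Any two solutions of Problem~\ref{prob} are
equivalent.
\end{thm}

The weight $\e^{-\alpha|z|^2}$ on $\C$ has kernel $\alpha\e^{\alpha z\bar\xi}$,
and the weight $(1-|z|^2)^{\alpha-1}$ on $\D$ has kernel
$\alpha(1-z\bar\xi)^{-\alpha-1}$. This gives the following consequence.

\begin{cor}\label{cor:balanced}
Let $\alpha>0$. A weight $\omega$ satisfies $R_\omega=\alpha\rho$ if and only if
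\[
\omega=|\e^{g}|^2\e^{-\alpha|z|^2}\quad(\Omega=\C),\qquad
\omega=|\e^{g}|^2(1-|z|^2)^{\alpha-1}\quad(\Omega=\D),
\]
for some holomorphic function $g$ on $\Omega$.
\end{cor}

On the plane, the problem is solved completely.

\begin{thm}\label{thm:exist}
If $\Omega=\C$, then Problem~\ref{prob} has a solution for every admissible $R$.
\end{thm}

\subsection{Motivation}
The equation $R_\omega=R$ says that the metric with potential
$\log K_\omega(z,z)$ is \emph{balanced} with respect to the measure $R\dA$.
For an ample line bundle on a compact manifold, existence and uniqueness
of such metrics go back to Bourguignon, Li and Yau \cite{BLY} and to Donaldson
\cite{Don}. Theorems~\ref{thm:unique} and \ref{thm:exist} extend this theory
to spaces of infinite dimension, with no condition on the solution at infinity.

The radial case has a separate history. R\'enyi and Vincze conjectured that
an entire function $f(x)=\sum a_jx^j$ with $a_j>0$ and
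\[
\int_0^\infty\frac{a_jx^j}{f(x)}\,\mathrm{d}x=1,\qquad j=0,1,2,\ldots,
\]
is a multiple of $\e^x$. These conditions mean that the weight
$1/f(|z|^2)$ has Bergman density $1$. Corollary~\ref{cor:balanced} is thus
the version of their conjecture without symmetry.

Finally, $R_\omega$ is the first intensity of the determinantal process
with kernel $K_\omega$. Within this class of processes, an admissible first
intensity therefore determines all higher correlations. In particular, the
Ginibre processes are the only members on $\C$ with constant positive intensity.

\subsection{Related work}
Miles and Williamson \cite{MW} proved the R\'enyi--Vincze conjecture.
Cuccu and Loi \cite{CL} used their theorem to characterize the Euclidean metric
among the Lebesgue-balanced metrics on $\C^n$ whose potential is a sum of
radial functions of the coordinates. Other rotation invariant problems
of this kind were studied by Greco and Loi \cite{GL} on the disk, and by Sun
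and Sun \cite{SS} on the plane. The general question of existence and
uniqueness of balanced metrics on noncompact domains was put forward
by Engli\v{s} \cite{Eng}.

Besides the Berezin potential \cite{HW}, we borrow the Ward identity of
Ameur, Hedenmalm and Makarov \cite{AHM}, in the pointwise form of Ameur, Kang and
Makarov \cite{AKM}. The decay of the kernels is of the type found by Christ
\cite{Chr} and Delin \cite{Del}. The sum rule in
Proposition~\ref{prop:pot} is akin to the Stillinger--Lovett rule
for plasmas, and to the identity of Arazy, Fisher, Janson and Peetre \cite{AFJP} for
Hilbert--Schmidt Hankel operators. We prove the versions that we use.

\begin{rem}
In \cite{Eng}, the reference measure is the volume form of the unknown metric. We
make no claim about that variant, nor about existence on the disk for a general $R$.
Theorem~\ref{thm:unique} does not carry over to $\C^n$ for $n\ge2$, where
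all the weights $\e^{-|Tz|^2}$ with $\det T=1$ have the same density.
\end{rem}

\subsection{Notation}
We write $\Delta=\partial\dbar$. With respect to $\mathrm{dA}$, we then have
$\Delta\log|z|^2=\dbar(1/z)=\delta_0$. Put
\[
\kappa=0,\quad q=|z|^2\quad(\Omega=\C),\qquad
\kappa=1,\quad q=-\log(1-|z|^2)\quad(\Omega=\D),
\]
so that $\Delta q=\rho$. Let $d$ be the distance of the metric $\rho|\mathrm{d}z|^2$,
and let $D(z,r)$ be the disks for $d$. \emph{Lipschitz} always refers to $d$.
We use the abbreviations
\[
\Phi(z)=\log K(z,z),\qquad J(z,\xi)=|K(z,\xi)|^2\omega(z)\omega(\xi).
\]
The kernel $J$ is symmetric, $J(z,\xi)\le R_\omega(z)R_\omega(\xi)$, and
$\int J(z,\xi)\dA(\xi)=R_\omega(z)$.

Let $\gamma$ be a holomorphic isometry of $\Omega$. Replacing $\omega$ by
$\omega\circ\gamma$ pulls back the measures $R_\omega\dA$ and $J\dA\dA$, and changes
$\Phi$ into $\Phi\circ\gamma+\log|\gamma'|^2$. We use this to move
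a given point to the origin.

\subsection{Background on the $\dbar$-equation}
A weight $\omega$ is \emph{regular}, with constant $M$, if there is a smooth
function $\psi$ with
\begin{equation}\label{eq:reg}
M^{-1}\le \frac{\omega\,\e^{\psi}}{\rho}\le M,\qquad
(\kappa+M^{-1})\rho\le\Delta\psi\le M\rho .
\end{equation}
This notion is invariant under isometries. In estimates for regular
weights, the constants depend only on $M$. Since $\psi$ is harmonic up to a bounded
error on $D(z,1)$, we have
\begin{equation}\label{eq:mean}
|f(z)|^2\omega(z)\le C\rho(z)\int_{D(z,1)}|f|^2\omega\dA
\end{equation}
for $f$ holomorphic on $D(z,1)$. In particular $R_\omega\le C\rho$. Moreover,
the equation $\dbar v=f$ has a solution with
\begin{equation}\label{eq:dbar}
\int_\Omega|v|^2\omega\dA\le C\int_\Omega|f|^2\rho^{-1}\omega\dA,
\end{equation}
provided that the right-hand side is finite. On the plane this follows from
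H\"ormander's estimate \cite{Hor},
\begin{equation}\label{eq:horm}
\int_\C|v|^2\e^{-\psi}\dA\le\int_\C\frac{|f|^2}{\Delta\psi}\,\e^{-\psi}\dA,
\end{equation}
valid for smooth $\psi$ with $\Delta\psi>0$. On the disk we apply to
$\varphi=\psi-q$ a theorem of Ohsawa \cite{Ohs} (see also \cite{BOC}): if
$\Delta\varphi\ge\delta\rho$ with $\delta>0$, there is a solution with
\[
\int_\D\frac{|v|^2\e^{-\varphi}}{1-|z|^2}\dA\le
C(\delta)\int_\D|f|^2\e^{-\varphi}(1-|z|^2)\dA .
\]

\section{The Berezin potential and a priori bounds}\label{s:berezin}

\subsection{The Ward identity}
In this subsection and the next, $K$ is the kernel of one of the following
spaces $H$:
\begin{itemize}
\item a nontrivial space $A^2_\omega$;
\item for $\Omega=\C$, the polynomials of degree less than $N$, normed by a bounded,
compactly supported function $\omega\ge0$ which is not zero almost everywhere.
\end{itemize}
In both cases $f/(\cdot-z)\in H$ whenever $f\in H$ and $f(z)=0$. Hence $K(z,z)>0$
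everywhere, and $\Phi$ is smooth and subharmonic. We write $R=K(z,z)\omega(z)$. The
Berezin density and its Cauchy transform at the base point are
\[
B(z,\xi)=\frac{|K(z,\xi)|^2}{K(z,z)}\,\omega(\xi),\qquad
\Cau(z)=\int_\Omega\frac{B(z,\xi)}{z-\xi}\dA(\xi).
\]

\begin{lem}\label{lem:ward}
We have $\dbar\Cau=R-\Delta\Phi$ in the sense of distributions. If
$R\le C_0\rho$, then $|\Cau|\le C\rho^{1/2}$, where $C$ depends only on $C_0$.
\end{lem}

\begin{proof}
Put $n_z(\xi)=\dbar_z\big(K(\xi,z)/K(z,z)\big)$. Then $n_z\in H$, with locally
bounded norm, and a computation gives $n_z(z)=0$ and $n_z'(z)=\Delta\Phi(z)$.
For fixed $\xi$,
\[
\dbar_z\frac{B(z,\xi)}{z-\xi}=R(\xi)\,\delta_\xi(z)
+K(z,\xi)\frac{n_z(\xi)}{z-\xi}\,\omega(\xi).
\]
We pair this with a test function in $z$ and integrate in $\xi$. The integrals
converge absolutely: near the diagonal by local boundedness, and elsewhere by the
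Cauchy--Schwarz inequality. As $n_z/(z-\cdot)\in H$, the reproducing property shows
that the last term contributes $-n_z'(z)$. This proves the identity.

Next, $B(z,\cdot)$ is a probability density, and $B(z,\xi)\le R(\xi)$. The second
fact bounds the contribution of $D(z,1)$ to $\Cau(z)$. The first bounds the rest,
since $|z-\xi|\ge c\rho(z)^{-1/2}$ outside $D(z,1)$.
\end{proof}

We shall use the lemma as follows. Suppose that $R\le C_0\rho$, and that $\Psi$ is
real with $\Delta\Psi=R$ on a disk or on $\C$. Then $\partial(\Phi-\Psi)+\Cau$
is holomorphic there. If $g$ is a primitive, then
\begin{equation}\label{eq:lip}
\partial\big(\Phi-\Psi-2\Re g\big)=-\Cau .
\end{equation}
The function in brackets is real, so it is Lipschitz, with a constant that
depends only on $C_0$.

\subsection{Solutions are regular}

\begin{lem}\label{lem:smooth}
There are constants $L$ and $M$, depending only on $C_0$, with the following
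property. If $R\le C_0\rho$, there is a smooth subharmonic function $\psi$ with
$|\psi-\Phi|\le M$ and $\Delta\psi\le M\rho$, such that
\[
\Delta\psi(z)\ge(\kappa+M^{-1})\rho(z)
\]
whenever $R\ge C_0^{-1}\rho$ on $D(z,L)$. If $\Delta\Phi>0$, then $\Delta\psi>0$.
\end{lem}

\begin{proof}
Since $\int_\Omega\rho\,\e^{-\kappa q}\dA=\infty$, we can choose $L$ so that
\[
\beta=(\e C_0)^{-1}\rho\,\e^{-\kappa q}\,1_{D(0,L)}
\]
is a probability density. The function
$p(\xi)=\int\beta(\eta)\log^+|\eta/\xi|^2\dA(\eta)$ is radial and nonnegative,
and vanishes outside $D(0,L)$. By Green's formula,
\[
\int p\,\Delta F\dA=\int\beta F\dA-F(0)
\]
for smooth $F$. Put $m=\int p\rho\dA=\int\beta q\dA$, and define
\[
\psi(z)=\frac1m\int\Phi(\gamma_z(\xi))\,p(\xi)\rho(\xi)\dA(\xi),
\]
where $\gamma_z$ is a holomorphic isometry with $\gamma_z(0)=z$. This radial
averaging fixes harmonic functions, and commutes with isometries and with
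$\rho^{-1}\Delta$. It therefore suffices to check the assertions at $z=0$, where
\begin{equation}\label{eq:lappsi}
m\,\Delta\psi(0)=\int p\,\Delta\Phi\dA=\int\beta\Phi\dA-\Phi(0).
\end{equation}
Apply \eqref{eq:lip} on $D(0,L)$, with $\Psi$ the logarithmic potential of
$R1_{D(0,L)}$. We find that $\Phi$ is harmonic there up to an error bounded in terms
of $C_0$. This gives the upper bounds for $|\psi-\Phi|$ and $\Delta\psi$.

For the lower bound, we combine Jensen's inequality with the sub-mean value property of
$\log|K(\cdot,0)|^2$:
\begin{align*}
0\ge\int\beta\log\frac{B(0,\cdot)}{\beta}\dA
&=\int\beta\Big(\log|K(\cdot,0)|^2-\Phi(0)-\Phi+\log\frac R\beta\Big)\dA\\
&\ge\Phi(0)-\int\beta\Phi\dA+1+\kappa m .
\end{align*}
Here we used that $R/\beta\ge\e^{1+\kappa q}$ on $D(0,L)$. By \eqref{eq:lappsi},
$\Delta\psi(0)\ge\kappa+1/m$.
\end{proof}

A solution of Problem~\ref{prob} equals $R\,\e^{-\Phi}$ after a change on a null
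set. By the lemma, \emph{every solution is then regular}, with a constant depending
only on $C_0$.

\subsection{The key estimates}
We now let $\omega$ be a regular weight. The next two results are proved in
\S\ref{s:estimates}.

\begin{lem}\label{lem:decay}
There is $\varepsilon>0$, depending only on $M$, such that
\begin{equation}\label{eq:decay}
\int_\Omega J(z,\xi)\,\e^{\varepsilon d(z,\xi)}\dA(\xi)\le C\rho(z),\qquad
J(z,\xi)\le C\rho(z)\rho(\xi)\,\e^{-\varepsilon d(z,\xi)} .
\end{equation}
If $R_\omega(z)\ge c\rho(z)$, then $J(z,\xi)\ge c'\rho(z)\rho(\xi)$ for
$d(z,\xi)\le s_0$, where $c'>0$ and $s_0\in(0,1]$ depend only on $c$ and $M$.
\end{lem}

In view of \eqref{eq:decay}, we may define
\[
\Lop v(z)=\int_\Omega J(z,\xi)\big(v(\xi)-v(z)\big)\dA(\xi),\qquad
\sigma(z)=\int_\Omega J(z,\xi)\,|\xi-z|^2\dA(\xi),
\]
for $v$ of polynomial growth in $d(0,\cdot)$. If such a $v$ is holomorphic, then
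$vK(\cdot,z)\in A^2_\omega$, and the reproducing property gives $\Lop v=0$.
A Lipschitz harmonic function is the real part of a Lipschitz holomorphic one, so
\begin{equation}\label{eq:harm}
\Lop h=0\qquad\text{if $h$ is harmonic and Lipschitz.}
\end{equation}

Following \cite{HW}, we introduce the Berezin potential
\[
\Pot(z,w)=\int_\Omega B(z,\xi)\log|w-\xi|^2\dA(\xi)-\log|w-z|^2,
\]
which solves $\Delta_w\Pot(z,\cdot)=B(z,\cdot)-\delta_z$. We integrate it over the
base point, against the Bergman density. That is, we put
\begin{gather*}
A(z,w)=R_\omega(z)\Pot(z,w)=\int_\Omega J(z,\xi)\log\Big|\frac{w-\xi}{w-z}\Big|^2\dA(\xi),\\
\Top v(w)=\int_\Omega v(z)A(z,w)\dA(z).
\end{gather*}
The kernel $A$ is real. We neither assert nor need that it is positive.

\begin{prop}\label{prop:pot}
For a regular weight, the following hold.
\begin{enumerate}
\item[(i)] $\int_\Omega|A(z,w)|\,(1+d(z,w))\dA(z)\le C$ for all $w\in\Omega$.
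\item[(ii)] If $|v|\le C(1+d(0,\cdot))$, then $\Delta\Top v=\Lop v$ in the sense
of distributions.
\item[(iii)] $\int_\Omega A(z,w)\dA(w)=\sigma(z)$.
\item[(iv)] The function $\Top1$ is almost everywhere equal to a constant $\lambda$.
We have $\lambda\ge\inf\sigma$ on the plane, and $\lambda=\int_\D\sigma\dA$ on the disk.
\end{enumerate}
\end{prop}

Parts (i) and (iv) say that $\Top$ acts on Lipschitz functions as multiplication by
$\lambda$, up to a bounded error. By part (ii), it takes the null space of $\Lop$ to
harmonic functions.

\section{Derivation of the nonlocal equation}\label{s:linear}

\subsection{Interpolating between two solutions}
Let $\omega_0=R\,\e^{-\Phi_0}$ and $\omega_1=R\,\e^{-\Phi_1}$ be two solutions
of Problem~\ref{prob}. By Lemma~\ref{lem:ward}, the function
$\partial(\Phi_1-\Phi_0)+\Cau_1-\Cau_0$ is holomorphic, say equal to $g'$.
Replacing $\omega_1$ by $|\e^g|^2\omega_1$ subtracts $2\Re g$ from $\Phi_1$.
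We may thus assume that
\[
u=\Phi_1-\Phi_0\quad\text{is Lipschitz,}
\]
and our task is to show that $u$ is harmonic. The weights
\[
\omega_t=\omega_0\,\e^{-tu}=\omega_0^{1-t}\omega_1^t,\qquad 0\le t\le1,
\]
are regular with a common constant, because \eqref{eq:reg} is preserved under
geometric means. A subscript $t$ indicates the objects associated with $\omega_t$.

\begin{lem}\label{lem:response}
For each $z$, the function $t\mapsto R_t(z)$ is Lipschitz and differentiable, with
$\partial_tR_t(z)=\Lop_tu(z)$.
\end{lem}

\begin{proof}
If $|t-s|$ is small, then $\e^{|t-s||u|}\le C\e^{\varepsilon d(0,\cdot)/2}$. By
\eqref{eq:decay}, $K_t(\cdot,\eta)$ then belongs to $A^2_{\omega_s}$, and $K_s(\cdot,z)$ to
$A^2_{\omega_t}$. Using both reproducing properties, we get
\begin{equation}\label{eq:resolvent}
K_t(z,\eta)-K_s(z,\eta)=\int_\Omega K_s(z,\xi)K_t(\xi,\eta)
\big(\omega_s(\xi)-\omega_t(\xi)\big)\dA(\xi).
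\end{equation}
We have $|\omega_s-\omega_t|\le|t-s|\,|u|\max(\omega_s,\omega_t)$. By the
Cauchy--Schwarz inequality and \eqref{eq:decay}, the right-hand side of
\eqref{eq:resolvent} is $\Ordo(|t-s|)$ for fixed $z$ and $\eta$. In particular $K_t$ is
continuous in $t$. Now take $\eta=z$, divide by $t-s$, and let $t\to s$. The
integrands are locally bounded, and \eqref{eq:decay} makes the tails uniformly
small. Hence
\[
\partial_tK_t(z,z)=\int_\Omega|K_t(z,\xi)|^2u(\xi)\,\omega_t(\xi)\dA(\xi).
\]
Since $\partial_t\omega_t=-u\omega_t$, the assertion follows.
\end{proof}

\subsection{The averaged operators}
In the rest of this section and in \S\ref{s:unique}, the symbols $J$, $A$, $\sigma$, $\Lop$, $\Top$ and $\lambda$
denote the integrals over $0\le t\le 1$ of the corresponding objects for
$\omega_t$. Then \eqref{eq:decay}, \eqref{eq:harm} and Proposition~\ref{prop:pot}
remain valid. As $R_1=R_0$, Lemma~\ref{lem:response} gives the equation
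\begin{equation}\label{eq:master}
\Lop u=0 .
\end{equation}

The same lemma and \eqref{eq:decay} show that $|\partial_tR_t|\le C\rho$. Hence
$R_t\ge\rho/(2C_0)$ for $t$ in an interval $[0,t_0]$ with $t_0>0$. By
Lemma~\ref{lem:decay},
\begin{equation}\label{eq:lower}
J(z,\xi)\ge c\rho(z)\rho(\xi)\qquad\text{if }d(z,\xi)\le s_0 .
\end{equation}
So $\sigma>0$ everywhere, and $\sigma$ is bounded below on the plane. It follows from
Proposition~\ref{prop:pot}(iv) that $\lambda>0$.

\section{Solving the nonlocal equation}\label{s:unique}

This section contains the proof of Theorem~\ref{thm:unique}. A function whose
distributional Laplacian is zero or nonnegative is identified with its
harmonic or subharmonic representative.

\subsection{Reduction to a bounded solution}
By \eqref{eq:master} and Proposition~\ref{prop:pot}(ii), the function
$h=\lambda^{-1}\Top u$ is harmonic. For almost every $w$,
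\[
\lambda\big(h(w)-u(w)\big)=\int_\Omega\big(u(z)-u(w)\big)A(z,w)\dA(z).
\]
The right-hand side is bounded, by Proposition~\ref{prop:pot}(i). Thus $v=u-h$ is
bounded. The harmonic function $h$ then has uniformly bounded oscillation on the disks
$D(z,1)$, so it is Lipschitz. By \eqref{eq:harm}, $v$ is a bounded Lipschitz
solution of $\Lop v=0$. It remains to show that $v$ is harmonic.

Since $\Lop v=0$, we have
\begin{equation}\label{eq:energy}
\Delta\Top(v^2)=\Lop(v^2)=\Gamma,\qquad
\Gamma(z):=\int_\Omega J(z,\xi)\big(v(\xi)-v(z)\big)^2\dA(\xi)\ge0 .
\end{equation}
So $\Top(v^2)$ is a bounded subharmonic function.

\subsection{The plane}
A bounded subharmonic function on $\C$ is constant. Hence $\Gamma=0$ almost
everywhere, and $v$ is constant by \eqref{eq:lower}. This proves
Theorem~\ref{thm:unique} for $\Omega=\C$.

\subsection{The disk}
Here, the boundedness of $\Top(v^2)$ yields only that
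\begin{equation}\label{eq:riesz}
\int_\D(1-|z|^2)\,\Gamma(z)\dA(z)<\infty .
\end{equation}
The function $\Top v$ is bounded and harmonic, hence Lipschitz. Therefore
\[
f=v-\lambda^{-1}\Top v
\]
is a bounded solution of $\Lop f=0$. As in \eqref{eq:energy}, the function
$S=\Top(f^2)$ is bounded and subharmonic. We will show that $f=0$.

Fix $0<\eta<1$ and $\ell>1$. Let $E$ be the set of points $w$ such that the
oscillation of $v$ on $D(w,2\ell)$ exceeds $\eta$.

\subsubsection*{The set $E$ is thin}
Let $w\in E$. Subdividing a geodesic, we find two points of $D(w,2\ell)$, at distance at
most $s_0/2$, where the values of $v$ differ by at least $\eta s_0/(9\ell)$. As $v$ is
Lipschitz, half of this difference persists on small disks of a fixed radius about
the two points. By \eqref{eq:lower},
\[
\int_{D(w,2\ell+1)}\Gamma\dA\ge\delta,
\]
where $\delta>0$ does not depend on $w$. We multiply by $(1-|w|^2)\rho(w)$,
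integrate over $E$, and use Fubini's theorem and \eqref{eq:riesz}. This gives
\begin{equation}\label{eq:thin}
\int_E\frac{\mathrm{dA}(w)}{1-|w|^2}<\infty .
\end{equation}

\subsubsection*{The function $S$ is small outside $E$}
For almost every $z$,
\[
\lambda f(z)=\int_\D\big(v(z)-v(\xi)\big)A(\xi,z)\dA(\xi).
\]
Let $w\notin E$ and $z\in D(w,\ell)$. We split the integral at $d(\xi,z)=\ell$ and apply
Proposition~\ref{prop:pot}(i), which gives $|f(z)|\le C(\eta+\ell^{-1})$. Splitting the
integral $\Top(f^2)(w)$ in the same way, we obtain
\begin{equation}\label{eq:small}
|S(w)|\le C(\eta+\ell^{-1})\qquad\text{for almost every }w\notin E .
\end{equation}
The constant $C$ is independent of $\eta$ and $\ell$.

\subsubsection*{Conclusion}
By \eqref{eq:thin}, there are radii $r\to1$ for which $E$ occupies a proportion of
the circle $|w|=r$ tending to zero. We may choose them so that \eqref{eq:small}
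holds almost everywhere on the rest of the circle. The circular means of $S$ increase
with the radius and $S$ is bounded, so all these means are at most $C(\eta+\ell^{-1})$.
Letting $\eta\to0$ and $\ell\to\infty$, we see that they are nonpositive. By
Proposition~\ref{prop:pot}(i) and (iii),
\[
0\ge\int_\D S\dA=\int_\D f^2\sigma\dA .
\]
Since $\sigma>0$, it follows that $f=0$. Thus $v$, and with it $u$, is harmonic.
This completes the proof of Theorem~\ref{thm:unique}.\qed

\section{Existence on the plane}\label{s:exist}

We prove Theorem~\ref{thm:exist} by passing to the limit from spaces of
polynomials.

\subsection{The finite-dimensional problem}
For $N\ge2$, let $D_N$ be the disk centered at the origin with
$\int_{D_N}R\dA=N$. These disks exhaust the plane. We recall the argument of
\cite{BLY,Don}. Let $\mathbf{m}(z)=(1,z,\ldots,z^{N-1})^{\mathsf T}$, and consider
\[
\mathcal F(G)=\int_{D_N}\log(\mathbf m^*G\,\mathbf m)\,R\dA
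\]
on positive definite matrices $G$ with $\det G=1$. The integrals of
$R\log|b^*\mathbf m|^2$ over $D_N$ are bounded below uniformly over unit vectors $b$.
Hence $\mathcal F(G)\ge N\log\|G\|-C_N$, and a minimizer $G$ exists. It satisfies
\[
\int_{D_N}\frac{\mathbf m\,\mathbf m^*}{\mathbf m^*G\,\mathbf m}\,R\dA=G^{-1},
\]
where the Lagrange multiplier is found by multiplying by $G$ and taking the trace.

Put $K_N(z,\xi)=\mathbf m(\xi)^*G\,\mathbf m(z)$ and $\Phi_N=\log K_N(z,z)$. The last
identity says that $K_N$ is the reproducing kernel of the polynomials of degree less
than $N$, for the function $\omega_N=R1_{D_N}\e^{-\Phi_N}$. The corresponding density
is $R1_{D_N}$. Also $\Delta\Phi_N>0$, because $\mathbf m$ and $\mathbf m'$ are
linearly independent at each point.

\subsection{Passage to the limit}
Fix a real $C^1$ solution of $\Delta\Psi=R$ on $\C$. By \eqref{eq:lip}, there are
holomorphic functions $g_N$ on $D_N$ such that
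\[
u_N=\Phi_N-\Psi-2\Re g_N
\]
is uniformly Lipschitz and $u_N(0)=0$. Along a subsequence, $u_N\to u$ locally
uniformly. We put $\Phi=\Psi+u$ and $\omega=R\,\e^{-\Phi}$. The theorem follows once we
show that $K_\omega(z,z)=\e^{\Phi(z)}$ for each $z$.

The function $\e^{-g_N}K_N(\cdot,z)K_N(z,z)^{-1/2}$ has norm one on $D_N$ for the weight
$R\,\e^{-\Psi-u_N}$, and its squared modulus at $z$ is $\e^{\Psi(z)+u_N(z)}$. By
Montel's theorem and Fatou's lemma, $K_\omega(z,z)\ge\e^{\Phi(z)}$.

For the converse, take $f\in A^2_\omega$ and $s>|z|+1$, and put
$\epsilon_s^2=\int_{|\xi|>s}|f|^2\omega\dA$. Let $\chi$ be a smooth function with values
in $[0,1]$, equal to $1$ for $|\xi|\le s$ and to $0$ for $|\xi|\ge s+1$, with
$|\nabla\chi|\le2$. Let $\psi_N$ be the function which Lemma~\ref{lem:smooth}
associates with $\Phi_N$. For large $N$ we have $\Delta\psi_N\ge M^{-1}$ on the support of
$\chi$. By \eqref{eq:horm}, there is then a function $v_N$ with
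\[
\dbar v_N=\e^{g_N}f\,\dbar\chi,\qquad
\int_\C|v_N|^2\e^{-\Phi_N}\dA\le C\epsilon_s^2,
\]
where $C$ depends only on $C_0$. The entire function $p_N=\chi\e^{g_N}f-v_N$ is square
integrable against $\e^{-\Phi_N}$, so it is a polynomial of degree less than $N$.
Therefore
\[
|p_N(z)|\,\e^{-\Phi_N(z)/2}\le\|p_N\|_{\omega_N}\le\|f\|_\omega+C\epsilon_s+\mathrm{o}(1).
\]
Since $v_N$ is holomorphic on $D(z,1)$ and $\Delta\psi_N\le M$, the argument for
\eqref{eq:mean} gives $|v_N(z)|\,\e^{-\Phi_N(z)/2}\le C\epsilon_s$. We let
$N\to\infty$ and then $s\to\infty$, and arrive at
$|f(z)|\,\e^{-\Phi(z)/2}\le\|f\|_\omega$. Hence $K_\omega(z,z)\le\e^{\Phi(z)}$, and the proof
of Theorem~\ref{thm:exist} is complete.\qed

\section{Estimates for the kernel and for the potential}\label{s:estimates}

In this section, $J$, $A$, $\sigma$, $\Lop$ and $\Top$ again refer to a single regular weight
$\omega$.

\subsection{The proof of Lemma~\ref{lem:decay}}
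We may assume that $z=0$ and $\omega(0)=1$. Put $f=K(\cdot,0)$, so that
$f(0)\le C$ and $J(0,\cdot)=|f|^2\omega$.

Let $\theta$ be a bounded smooth function on $[0,\infty)$ which vanishes on $[0,1]$ and
satisfies $0\le\theta'\le1$ and $|\theta''|\le2$. Put
$\tau=\varepsilon\,\theta(d(0,\cdot))$. Then $|\dbar\tau|^2\le\varepsilon^2\rho$ and
$|\Delta\tau|\le C\varepsilon\rho$. For small $\varepsilon$, the weight $\e^{-2\tau}\omega$ is
thus regular with constant $2M$.

Write $X=\|\e^\tau f\|_\omega$. By \eqref{eq:dbar}, there is a solution of
$\dbar v=\dbar(\e^{2\tau}f)$ with $\|\e^{-\tau}v\|_\omega\le C\varepsilon X$. It is
holomorphic on $D(0,1)$, so $|v(0)|\le C\varepsilon X$ by \eqref{eq:mean}. As $\tau$
is bounded, $\e^{2\tau}f-v$ belongs to $A^2_\omega$. Hence
\[
X^2=\langle\e^{2\tau}f-v,f\rangle_\omega+\langle v,f\rangle_\omega
=f(0)-v(0)+\langle v,f\rangle_\omega\le C+C\varepsilon X+C\varepsilon X^2 .
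\]
For small $\varepsilon$ this gives $X\le C$, uniformly in $\theta$. Letting $\theta$
tend to a function with $\theta(s)\ge s-2$, we obtain the first estimate in
\eqref{eq:decay}. The second follows from the first and \eqref{eq:mean}.

On $D(0,1)$ we can write $\psi=2\Re g+\Ordo(1)$ with $g$ holomorphic. Then
$J(0,\cdot)$ is comparable there to $|f\e^{-g}|^2$. The holomorphic function $f\e^{-g}$ is
bounded by a constant, and it is bounded below at the origin if
$J(0,0)=R_\omega(0)^2\ge c^2$. The last assertion now follows from the Cauchy
estimates.\qed

\subsection{Integrability of the potential}
We prove Proposition~\ref{prop:pot}(i).

\subsubsection*{The plane}
We claim that
\begin{equation}\label{eq:Aplane}
|A(z,w)|\le C\,\frac{1+\log^+(1/|z-w|)}{(1+|z-w|)^4},
\end{equation}
which implies (i). For $|z-w|\le1$ this is immediate from \eqref{eq:decay}. For
$|z-w|>1$, put $\zeta=(\xi-z)/(w-z)$. Since $\Lop$ annihilates polynomials,
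\[
A(z,w)=\int_\C J(z,\xi)\Big(\log|1-\zeta|^2+2\Re\big(\zeta+\tfrac12\zeta^2
+\tfrac13\zeta^3\big)\Big)\dA(\xi).
\]
The bracket is $\Ordo(|\zeta|^4)$ for $|\zeta|\le\frac12$. By the pointwise bound in
\eqref{eq:decay}, the region $|\zeta|>\frac12$ contributes an amount which is
exponentially small in $|z-w|$. This proves \eqref{eq:Aplane}.

\subsubsection*{The disk}
The function $\log|1-\bar w\xi|^2$ is bounded and harmonic in $\xi$. By \eqref{eq:harm},
\begin{equation}\label{eq:Adisk}
A(z,w)=\int_\D J(z,\xi)\big(\mathfrak g(\xi,w)-\mathfrak g(z,w)\big)\dA(\xi),\qquad
\mathfrak g(\xi,w)=\log\Big|\frac{\xi-w}{1-\bar w\xi}\Big|^2 .
\end{equation}
This formula is M\"obius invariant, so it suffices to treat $w=0$.

For $|z|<\frac12$ we have $|A(z,0)|\le C\log(1/|z|)$, by \eqref{eq:decay}. For
$|z|\ge\frac12$, we subtract the harmonic function $2\Re((\xi-z)/z)$ from
$\log|\xi/z|^2$. The remainder is bounded in modulus by $C|\xi-z|^2$ when $|\xi|\ge\frac14$,
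and by $C\log(1/|\xi|)$ otherwise. Thus
\begin{equation}\label{eq:Abound}
|A(z,0)|\le C\sigma(z)+C\int_{|\xi|<1/4}J(z,\xi)\log\frac1{|\xi|}\dA(\xi).
\end{equation}
By the symmetry of $J$ and \eqref{eq:decay}, the last term has a bounded integral against
$1+d(z,0)$.

To estimate $\sigma$, observe that $(\bar\xi-\bar z)K(\xi,z)$ is orthogonal to
$A^2_\omega$ as a function of $\xi$. It is therefore the solution of minimal norm to
$\dbar v=K(\cdot,z)$, and \eqref{eq:dbar} gives
\[
\sigma(z)\le C\int_\D J(z,\xi)\rho(\xi)^{-1}\dA(\xi).
\]
We use $1+d(z,0)\le(1+d(z,\xi))(1+d(\xi,0))$ and integrate first in $z$. By
\eqref{eq:decay},
\[
\int_\D\sigma(z)(1+d(z,0))\dA(z)\le C\int_\D(1+d(\xi,0))\dA(\xi)<\infty .
\]
Together with \eqref{eq:Abound}, this proves (i).

\subsection{The potential equation}
Let $\chi\in C_c^\infty(\Omega)$. The definition of $A$ gives
\[
\int_\Omega A(z,w)\Delta\chi(w)\dA(w)=\Lop\chi(z).
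\]
By (i), \eqref{eq:decay} and the symmetry of $J$,
\[
\int_\Omega\Top v\,\Delta\chi\dA=\int_\Omega v\,\Lop\chi\dA=\int_\Omega\chi\,\Lop v\dA,
\]
all integrals being absolutely convergent. This is (ii).

We turn to (iii). On the plane, the mean of $A(z,\cdot)$ over the circle $|w-z|=s$ is
\[
\int_\C J(z,\xi)\log^+\frac{|\xi-z|^2}{s^2}\dA(\xi).
\]
Integration against $2s\,\mathrm{d}s$ yields $\sigma(z)$. On the disk, we insert
$\int_\D\mathfrak g(\xi,w)\dA(w)=|\xi|^2-1$ into \eqref{eq:Adisk}, and get
$\Lop(|\cdot|^2)(z)$. This equals $\sigma(z)$, since $|\xi|^2-|\xi-z|^2$ is an affine
function of $\xi$.

\subsection{The sum rule}
It remains to prove (iv).

\subsubsection*{The plane}
By (i) and (ii), $\Top1$ is bounded and harmonic, hence a constant $\lambda$. By
\eqref{eq:Aplane}, the integrals of $A$ over $\C\times D(0,r)$ and over
$D(0,r)\times\C$ differ by $\Ordo(r)$. The first equals $\lambda r^2$. By (iii), the second is
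at least $r^2\inf\sigma$. Thus $\lambda\ge\inf\sigma$.

\subsubsection*{The disk}
Liouville's theorem is not available here. We replace it by an integrated form of the
property which singles out the Berezin potential in \cite{HW}, namely that its
gradient is divisible by the Bergman kernel.

Let $\chi\in C_c^\infty(\D)$, and put
$F(\xi)=\int\log|w-\xi|^2\,\partial\chi(w)\dA(w)$. Then $F$ is bounded and smooth, with
$\dbar F=\chi$. By (i) and Fubini's theorem,
\begin{equation}\label{eq:sumrule}
\int_\D(\Top1)\,\partial\chi\dA=\int_\D\Lop F\dA .
\end{equation}
Choose an orthonormal basis $e_0,e_1,\ldots$ of $A^2_\omega$ such that $e_j$ vanishes to
order at least $j$ at the origin. Let $\Pop$ be the orthogonal projection onto
$A^2_\omega$, and put $v_j=Fe_j-\Pop(Fe_j)$. Expanding $K$ in this basis, we find that
\[
\Lop F=-\omega\sum_j v_j\,\bar e_j .
\]
The function $v_j$ is the minimal solution of $\dbar v_j=\chi e_j$, so
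$\|v_j\|_\omega\le C\|\chi e_j\|_\omega$ by \eqref{eq:dbar}. The functions $e_j$ are
uniformly bounded on compact subsets of $\D$. By the Schwarz lemma, they tend to zero
geometrically on the support of $\chi$. Thus $\sum_j\|v_j\|_\omega<\infty$, and the series
may be integrated term by term. Each term has integral
$\langle v_j,e_j\rangle_\omega=0$.

By \eqref{eq:sumrule}, it follows that $\partial\,\Top1=0$. As $\Top1$ is real, it is a
constant $\lambda$. Finally, (i) and (iii) give
$\lambda=\int_\D\Top1\dA=\int_\D\sigma\dA$. The proof of Proposition~\ref{prop:pot} is
complete.\qed

\end{document}
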